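# Green's degree formula for near-group and Haagerup–Izumi categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend every near-group fusion category of type $G+|G|$, with $|G|$ odd, to a series of fusion categories of type $A_{n-1}$, and we classify the simple objects of their Drinfeld centers. The answer is Green's classification of the characters of $GL_n(\mathbb F_q)$. The prime power $q$ is replaced by a real quadratic unit, and the irreducible polynomials are replaced by the closed orbits of a hyperbolic automorphism of the torus. In particular, each Haagerup–Izumi category of odd order begins an infinite series of modular categories whose ranks and dimensions are given in closed form.

## 1. Introduction

### Origin of the problem

Izumi [I1] proposed two series of fusion categories generalizing those of the Haagerup subfactor and of $E_6$. The first consists of the Haagerup–Izumi categories. The second consists of the near-group categories of type $G+|G|$. These have a group $G$ of invertible objects and one further simple object $\rho$, with
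$$\rho\otimes\rho=\bigoplus_{g\in G}g\ \oplus\ |G|\,\rho .$$
Equivariantization turns a Haagerup–Izumi category of odd order $m$ into a near-group category with $|G|=m^2$, and changes the center only by a pointed factor [I2, GSY]. We therefore work with near-group categories.

Put $N=|G|$, and let $\varepsilon>1$ satisfy $\varepsilon+\varepsilon^{-1}=N+2$. In every computed case, the simple objects of the center have dimensions $1$, $\varepsilon$, $\varepsilon+1$ and $\varepsilon-1$. These are the character degrees of $GL_2(\mathbb F_q)$ at $q=\varepsilon$. We show that this is the case $n=2$ of a theory valid for all $n$.

### What was known

Huang [Hu], and independently Gannon, Schopieray and Yadav [GSY], constructed Haagerup–Izumi categories for all odd cyclic groups. Radchenko and Wheeler [RW] constructed near-group categories for all groups $\mathbb Z/a\times\mathbb Z/b$. Their input is a matrix $\gamma\in SL_2(\mathbb Z)$ of trace $N+2$, and $G$ is its group of fixed points on the torus. To my knowledge it is open whether every near-group category arises this way.

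The centers of unitary near-group categories were studied in [I1, EG]. The modular data for untwisted Haagerup–Izumi categories of odd order are determined in [GSY]. Schopieray, Wang and Yu [SWY] treat general near-group categories, leaving the dimensions in one block of the center open in some cases. All of these results on centers concern $n=2$.

### The construction

A near-group category can be read as a Hecke relation $T^2=1+\sigma T$. Here $T$ exchanges two layers of an abelian theory, and $\sigma$ is a twisted sector of dimension $\sqrt N$. With $n$ layers we prove the braid relations and obtain a fusion category $\mathcal H_n$. Induction between the centers gives a Hopf algebra, which reduces the classification to cuspidal objects. We count these by comparing the sum of their dimensions with the sum of the squares.

Several ideas are borrowed. The Hecke relation above is an orbifold datum in the spirit of [CRS], and its diagrams resemble the weaves of [CZ]. We construct $\mathcal H_n$ by categorifying the commuting-operator proof of the basis theorem for Hecke algebras [Bo]. The Hopf algebra method is Zelevinsky's [Z]. The sum of dimensions is an analogue of the theorem of Gow and Klyachko [Go, Kl] that the character degrees of $GL_n(\mathbb F_q)$ add up to the number of invertible symmetric matrices.

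The proof uses no special functions. It applies to any category with the given fusion rules.

## 2. Overview

Let $G$ be abelian of odd order $N$, and let $\mathcal N$ be a complex near-group category of type $G+N$. After a Galois conjugation we may assume that $\mathcal N$ is pseudo-unitary [Th]; then $\dim\rho=\varepsilon-1$. Put
$$\psi_n=\prod_{i=1}^n(\varepsilon^i-1),\qquad o_n=\frac1n\sum_{k\mid n}\mu(n/k)\,(\varepsilon^k+\varepsilon^{-k}-2).$$
The integer $o_n$ is the number of closed orbits of length $n$ on $\mathbb R^2/\mathbb Z^2$ of any $\gamma\in SL_2(\mathbb Z)$ with trace $N+2$.

**Theorem 2.1.** *There are pseudo-unitary fusion categories $\mathcal H_n$, containing $\mathcal N$ for $n\ge2$, and modular categories $\mathcal D_n$, such that $Z(\mathcal H_n)$ is the Deligne product of $\mathcal D_n$ and a pointed category of rank $N^n$. Each $\mathcal D_n$ has a distinguished set $\Theta_n$ of simple objects, called cuspidal of degree $n$, with the following properties.*

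1. *$|\Theta_n|=o_n$.*
2. *The simple objects $V_\lambda$ of $\mathcal D_n$ are indexed by the functions $\lambda$ from $\bigsqcup_d\Theta_d$ to partitions with $\sum_X\deg(X)\,|\lambda(X)|=n$. Induction from $\mathcal D_a\boxtimes\mathcal D_b$ to $\mathcal D_{a+b}$ follows the Littlewood–Richardson rule.*
3. *With $\varepsilon_X=\varepsilon^{\deg X}$, the dimensions and twists are*
$$\dim V_\lambda=\psi_n\prod_X s_{\lambda(X)}(\varepsilon_X^{-1},\varepsilon_X^{-2},\varepsilon_X^{-3},\dots),\qquad \theta(V_\lambda)=\prod_X\theta(X)^{|\lambda(X)|}.$$

*In particular,*
$$1+\sum_{n\ge1}\operatorname{rank}(\mathcal D_n)\,t^n=\prod_{k\ge1}\frac{(1-t^k)^2}{(1-\varepsilon t^k)(1-\varepsilon^{-1}t^k)} .$$

Here $s_\lambda$ is a Schur function. The dimension formula is Green's [Gr; Ma, Ch. IV] with $q=\varepsilon$.

For the category of [Hu] on $\mathbb Z/m$, take $N=m^2$; then $\varepsilon$ is the square of the noninvertible Frobenius–Perron dimension. For the Haagerup category, $\mathcal D_1,\mathcal D_2,\mathcal D_3$ have ranks $9$, $108$ and $1170$. The middle number is $9$ times the rank of the Haagerup center. In general $\mathcal D_3$ has rank $N(N+1)(N+4)$:

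| Dimension | Number of simple objects |
|---|---|
| $1,\ \varepsilon^2+\varepsilon,\ \varepsilon^3$ | $N$ each |
| $\varepsilon^2+\varepsilon+1,\ \varepsilon^3+\varepsilon^2+\varepsilon$ | $N(N-1)$ each |
| $(\varepsilon+1)(\varepsilon^2+\varepsilon+1)$ | $\binom N3$ |
| $\varepsilon^3-1$ | $N^2(N+3)/2$ |
| $(\varepsilon-1)(\varepsilon^2-1)$ | $N(N+2)(N+4)/3$ |

The proof has four steps.

1. **Rewrite the near-group category.** Its associator becomes a pair of operators on twisted sectors of a permutation action.
2. **Construct $\mathcal H_n$.** The braid relations reduce to the pentagon of $\mathcal N$ and one scalar condition.
3. **Reduce to cuspidal objects.** A Mackey formula gives the Hopf algebra. Traces on the Hecke algebra give each cuspidal dimension up to a positive integer factor.
4. **Count.** Twisted Frobenius–Schur indicators force every such factor to be one.

### Notation

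We write $v=\varepsilon^{1/2}$, $Q=\varepsilon^{-1}$ and $z=\sqrt N=v-v^{-1}$.

| Symbol | Meaning |
|---|---|
| $W,\ \ell,\ w_0$ | $S_n$, its length function and its longest element |
| $s,s'$; $\alpha_s$ | simple reflections; the simple root of $s$ |
| $\mathcal C,\ \otimes,\ d_0$ | category of twisted sectors, its product and its dimensions |
| $\mathcal H,\ \odot,\ \dim$ | deformed category, its product and its dimensions |
| $\mathcal T,\ \Gamma=G^n$ | their common pointed subcategory and its group |
| $(x;y)_k$ | $\prod_{i=0}^{k-1}(1-xy^i)$ |

# Part I. Rank one

## 3. Permutation-twisted sectors

Let $q$ be a nondegenerate quadratic form on $G$, and let $\mathcal A$ be the associated pointed modular category. Some even lattice has a conformal net $\mathfrak A$ with representation category $\mathcal A$ [B1, Theorem 3.6]. By Müger's theorem [Mü], the representations of $\mathfrak A^{\otimes n}$ twisted by permutations form a strict $W$-crossed braided fusion category
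$$\mathcal C=\mathcal C^{(n)}=\bigoplus_{w\in W}\mathcal C_w,\qquad \mathcal C_w\ne0,\qquad \mathcal C_e=\mathcal T=\mathcal A^{\boxtimes n}.$$
Thus $W$ acts by $Y\mapsto{}^wY$, and for $X\in\mathcal C_x$ there are isomorphisms $c_{X,Y}:X\otimes Y\to{}^xY\otimes X$. They are natural, $W$-invariant and multiplicative in each variable. Each $\mathcal C_w$ is an invertible $\mathcal T$-bimodule [ENO2].

Two more properties are immediate from the description of $\mathcal C$ by endomorphisms.

- **(N1)** Objects can be placed on chosen tensor factors, and $W$ acts by moving the factors. This identifies $\mathcal C^{(a)}\boxtimes\mathcal C^{(b)}$ with the part graded by $S_a\times S_b$. Objects on disjoint sets of factors braid by the identity.
- **(N2)** The involution of $\mathfrak A$ lifting $-1$ gives a strict involution $X\mapsto\overline X$ of $\mathcal C$. It preserves the grading, action and braiding, and it inverts $\Gamma$.

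**Lemma 3.1.** *The simple objects of $\mathcal C_w$ form a torsor under $\Gamma/(1-w)\Gamma$. They have $d_0=z^{\,n-\operatorname{cyc}(w)}$, where $\operatorname{cyc}(w)$ is the number of cycles.*

*Proof.* The module $\mathcal C_w$ is indecomposable, so $\Gamma$ acts transitively on its simple objects. The braiding gives $\xi\otimes X\cong{}^w\xi\otimes X$, so $(1-w)\Gamma$ stabilizes $X$.

Conversely, double braiding with a $w$-invariant $\eta\in\Gamma$ is a scalar on each simple object. Tensoring by $\xi$ multiplies this scalar by the pairing of $\eta$ and $\xi$. Hence the stabilizer lies in $(\Gamma^w)^\perp=(1-w)\Gamma$. Finally, $X\otimes X^*$ is the sum of the elements of the stabilizer. ∎

For $n=2$, duality acts on the $G$-torsor $\operatorname{Irr}\mathcal C_s$ by a reflection. As $N$ is odd, there is a unique self-dual simple object $\sigma\in\mathcal C_s$. We have $\sigma\otimes\sigma=\bigoplus_g(g,-g)$, so $\sigma$ generates a Tambara–Yamagami category $\langle\sigma\rangle$. Choose $j:{}^s\sigma\to\sigma$ with $j\circ{}^sj=1$; it is unique up to sign.

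For general $n$, place $\sigma$ on the two factors exchanged by a transposition $r$, and call the result $\sigma_r$. Using $j$, we have coherent identifications ${}^w\sigma_r=\sigma_{wrw^{-1}}$. We call the $\sigma_r$ *genons* and their tensor products *genon words*. Write
$$B:\sigma_r\sigma_{r'}\to\sigma_{rr'r}\sigma_r$$
for the braiding, and $B_i$ for its action in positions $i,i+1$ of a word. The $B_i$ satisfy the braid relations.

If $r\neq r'$ commute, then $B^2=1$ by (N1). If they do not commute, then $\sigma_r\sigma_{r'}$ is simple by Lemma 3.1, so $B^3$ is a scalar $\omega$. By $W$-invariance, $\omega$ does not depend on the pair.

**Lemma 3.2.** *Let $a=(12)$, $b=(23)$, $r=(13)$, and $U=B_2B_1^2B_2$. On $\sigma_a\sigma_a\sigma_r$ and on $\sigma_b\sigma_b\sigma_r$,*
$$U=\omega B_2B_1^{-1}B_2,\qquad B_1U^2=\omega^3 .$$
*Moreover, $B$ acts on $\mathbf 1\subset\sigma\sigma$ by $\omega^3$.*

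*Proof.* The factor $B_1^2$ in $U$ acts on a noncommuting pair, so it equals $\omega B_1^{-1}$. The same holds for the middle factor $B_2^2$ in $U^2$. Hence
$$U^2=\omega^3B_2B_1^{-1}B_2^{-1}B_1^{-1}B_2=\omega^3B_1^{-1}.$$
The operator $U$ is the double braiding of the first two genons with $\sigma_r$. By naturality, $U^2$ is the identity on $\mathbf 1\otimes\sigma_r$. ∎

## 4. The near-group associator

Consider any $\mathbb Z/2$-crossed braided category with a simple odd object $\sigma$ and an isomorphism $j$ as above. For homogeneous $X,Y$ put
$$X\odot Y=\begin{cases}X\otimes Y\ \oplus\ \sigma\otimes X\otimes Y,&X,Y\text{ both odd},\\ X\otimes Y,&\text{otherwise.}\end{cases}$$
We put an iterated product in *normal form* by using $c$ to move every $\sigma$ to the left of the factors $X,Y,\dots$, keeping the copies of $\sigma$ in order. The product becomes a sum of terms $M\otimes X\otimes Y\otimes\cdots$, with $M$ a genon word. For three odd factors, either bracketing gives $M=\sigma$ in even degree and $M=\mathbf 1\oplus\sigma\sigma$ in odd degree.

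Let $\kappa\ne0$ be a scalar and $F$ an automorphism of $\mathbf 1\oplus\sigma\sigma$. Define
$$X\odot(Y\odot Z)\to(X\odot Y)\odot Z$$
to be $(\kappa,F)$ for three odd factors, and the identity in normal form otherwise. We call $(\kappa,F)$ a *datum* if the pentagon holds.

By naturality of $c$, only four odd factors impose a condition, and that condition involves only genon words. With $K=1\oplus\kappa$, its even component is
$$F\,K\,{}^sF=1\oplus\kappa^2B. \tag{4.1}$$
The left side is the path with three edges. On the other path each edge contributes $\kappa$, and one edge also exchanges the two genons of $(X_1\odot X_2)\odot(X_3\odot X_4)$.

**Proposition 4.1.** *The form $q$ and the lattice can be chosen so that $\mathcal C^{(2)}$ has a datum with $(\langle\sigma\rangle,\odot)\simeq\mathcal N$ and $\kappa\omega=1$.*

*Proof.* Write $\mathcal N=\mathcal P\oplus\mathcal M$, where $\mathcal P$ is the pointed part. Since $\mathcal M$ has rank one, $\mathcal P=\mathrm{Vec}_G$.

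*1. The bimodule $\mathcal M$ is invertible.* Its two actions commute up to a bicharacter $\chi$, and we must show that $\chi$ is nondegenerate. This is Izumi's argument [I2].

Let $X_g$ be the automorphism of $\rho\otimes\rho$ that passes $g$ from one factor to the other, normalized to be $1$ on $\mathbf 1$. It has finite order and acts on the summand $h$ by $\chi(g,h)^{\pm1}$. For $g\ne0$ its trace is zero, since a partial trace factors through a morphism $g\to\mathbf 1$.

Suppose $\chi(g,\cdot)=1$. Then the trace of $X_g$ on $\operatorname{Hom}(\rho,\rho\otimes\rho)$ is $-N/(\varepsilon-1)$. This is a sum of $N$ roots of unity with the Galois conjugate $\varepsilon-1>N$, which is impossible.

*2. A datum in a relative center.* The product of $\mathcal N$ gives bimodule functors from $\mathcal M\boxtimes_{\mathcal P}\mathcal M$ to $\mathcal P$ and to $\mathcal M$. The first is an equivalence. Consider the component of the associator of $\rho,\rho,\rho$ that passes through $\mathcal P$ on both sides. It is nonzero by rigidity, hence invertible. By [ENO2] it has two rescalings, differing by a sign, which make $\mathcal K=\mathcal P\oplus\mathcal M$ a Tambara–Yamagami category.

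The relative center $Z_{\mathcal P}(\mathcal K)$ is $\mathbb Z/2$-crossed braided. Its objects and morphisms describe, by tensoring, the bimodule functors between the components of $\mathcal K$ and their natural transformations [GNN]. So the second functor is $X\boxtimes Y\mapsto S\otimes X\otimes Y$, where $S$ has underlying object $\rho$. The associator of $\mathcal N$ consists of an isomorphism ${}^sS\cong S$ and an automorphism $F$ of $\mathbf 1\oplus S\otimes S$. It is therefore a datum for $S$.

*3. $F$ does not preserve both summands.* Each bracketing of $\operatorname{Hom}(\rho,\rho^{\otimes4})$ has two inner edges. For each edge there is a nonzero subspace on which its label is invertible, and these two subspaces are independent. If $F$ were block diagonal, each associator would carry these two subspaces to the corresponding two for the next bracketing. Following them around the five edges of the pentagon exchanges them. This contradicts the pentagon axiom.

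It follows that $\mathbf 1\subset S\otimes S$. Thus $\langle S\rangle$ is a crossed braided Tambara–Yamagami category, monoidally equivalent to $\mathcal K$.

*4. Transfer to $\mathcal C^{(2)}$.* For odd $G$, such a category is determined up to equivalence by its Tambara–Yamagami sign and the quadratic form on its invertible objects [Ga; GLM, Theorem 3.2 and Remark 3.4]. For $\langle S\rangle$ the form is $\chi(g,g)^{\pm1}$, whichever sign was chosen in step 2. For $\langle\sigma\rangle$ it is $q^2$. Choose $q$ so that the forms agree, and then choose the sign in step 2 so that $\langle S\rangle\simeq\langle\sigma\rangle$. This transfers the datum.

*5. The scalar condition.* On the two copies of $\mathbf 1$ in $\mathbf 1\oplus\sigma\sigma$, let $F$ have matrix $A=(a_{ik})$. The element $s$ acts on $\operatorname{Hom}(\mathbf 1,\sigma\sigma)$ by a sign $\eta$. By (4.1) and Lemma 3.2,
$$A\operatorname{diag}(1,\kappa\eta)\,A=\operatorname{diag}(1,\eta\kappa^2\omega^3).$$
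By step 3, $A$ is not diagonal, so $a_{11}=-\kappa\eta\,a_{22}$. Then the lower right entry of the left side is $(\kappa\eta)^{-1}$ times the upper left entry. Hence $(\kappa\omega)^3=1$.

Now add a copy of $E_8$ to the lattice. For the $E_8$ net, a transposition is non-anomalous and a $3$-cycle is anomalous [B2, Proposition 3.1]. By the first fact, its genon generates the trivial crossed extension of $\mathrm{Vec}$, and we can choose its $j$ so that $B=1$ on $\sigma\sigma$. The datum thus passes to the enlarged lattice with the same $\kappa$.

The scalar $\omega$ is multiplied by $\omega_{E_8}$, a cube root of unity by Lemma 3.2. The twist of the $3$-cycle sector $\sigma_a\sigma_b$ is $B^2$. Its cube $\omega_{E_8}^2$ is the anomaly of the $3$-cycle, so $\omega_{E_8}\neq1$. Adding at most two copies of $E_8$ therefore gives $\kappa\omega=1$. ∎

We fix this lattice for all $n$. For a root $\alpha=(i,k)$, let $F_\alpha$ be $F$ placed on the ordered pair of factors $(i,k)$. Then ${}^wF_\alpha=F_{w\alpha}$.

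# Part II. The categories $\mathcal H_n$

## 5. Commuting left and right actions

For each simple reflection $s$, the datum makes $\mathcal H_s=(\mathcal T\oplus\mathcal C_s,\odot)$ a fusion category. It is rigid because it is generated by $\mathcal T$ and a copy of $\mathcal N$.

Let $\mathcal T$ act on $\mathcal C$ by $\otimes$ on both sides. For $X\in\mathcal C_w$ and $Y\in\mathcal C_s$ put
$$\begin{aligned}Y\odot X&=Y\otimes X\ \oplus\ \mathbf 1_{\{sw<w\}}\,\sigma_s\otimes Y\otimes X,\\ X\odot Y&=X\otimes Y\ \oplus\ \mathbf 1_{\{ws<w\}}\,\sigma_{wsw^{-1}}\otimes X\otimes Y.\end{aligned}\tag{5.1}$$
The associators are the identity in normal form, with three exceptions. In them, $(\kappa,F_\alpha)$ means $\kappa$ on the term with one genon and $F_\alpha$ on the other two terms.

- **(A1)** For $(Y,Y',X)$ with $Y,Y'\in\mathcal C_s$ and $sw<w$, use $(\kappa,F_{\alpha_s})$.
- **(A2)** For $(X,Y,Y')$ with $Y,Y'\in\mathcal C_s$ and $ws<w$, use $(\kappa,F_{-w\alpha_s})$.
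- **(A3)** Consider $(Y,X,Y')$ with $Y\in\mathcal C_s$, $Y'\in\mathcal C_{s'}$, $sw<w$ and $ws'<w$. If $sw=ws'$, use $(\kappa,F_{\alpha_s})$. Otherwise use $B:\sigma_s\sigma_{srs}\to\sigma_r\sigma_s$ on the term with two genons, where $r=ws'w^{-1}$.

We call the associators for triples $(Y,X,Y')$ *squares*.

**Lemma 5.1.** *For all $s,s'$, these rules make $\mathcal C$ an $(\mathcal H_s,\mathcal H_{s'})$-bimodule category.*

*Proof.* A pentagon with an acting factor in $\mathcal T$ commutes by naturality of $c$. On a coset $\langle s\rangle x$ or $x\langle s'\rangle$, with $x$ minimal, the genon words and associators are those of the rank-one datum for the root $\alpha_s$ or $x\alpha_{s'}$. This proves the two module pentagons.

For the mixed pentagons, fix the double coset $\langle s\rangle w\langle s'\rangle$. If it has two elements $x<sx=xs'$, then $x\alpha_{s'}=\alpha_s$. The words and associators are then those of $\mathcal H_s$ acting on itself.

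If it has four elements, right multiplication by $s'$ does not affect whether $s$ is a descent, and conversely. For factors $(Y,Y',X,Y'')$, the terms in which $Y''$ creates a genon state that $c_{M,\sigma}$ is natural in $M$, for the associator of $(Y,Y',X)$. On the other terms both sides equal that associator. For factors $(Y,X,Y',Y'')$, the terms in which $Y$ creates a genon state that $c_{\sigma,M}$ is natural in $M$. The other terms agree because ${}^sF_\alpha=F_{s\alpha}$. ∎

## 6. The braid relations

Let $\mathcal E$ be the monoidal category of linear endofunctors of $\mathcal C$ equipped with a right $\mathcal H_s$-module structure for every $s$, all agreeing on $\mathcal T$. Its morphisms respect all these structures. The right actions generate $\mathcal C$ from $\mathbf 1$, so evaluation at $\mathbf 1$ is a faithful functor $\mathcal E\to\mathcal C$. By Lemma 5.1, each $\mathcal H_s$ maps monoidally to $\mathcal E$.

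Let $\mathbf i$ be a word in the simple reflections, with product $u$. Iterating the first rule of (5.1) on $\mathcal C_w$ gives a list $\mathbf i\cdot w$ of genon words. Each is attached to a *state*, the degree of the resulting term. Define $w\cdot\mathbf i$ similarly from the second rule. For $X\in\mathcal C_u$ put
$$L_{\mathbf i}(X):\ X'\longmapsto\bigoplus_{M\in\mathbf i\cdot w}M\otimes X\otimes X'\qquad(X'\in\mathcal C_w).$$
If $X=Y_1\otimes\dots\otimes Y_k$ is a product along $\mathbf i$, this is the composite of the functors $Y_i\odot-$, so it lies in $\mathcal E$. Its module structures consist of $c_{X,\sigma}$ and operators on genon words. They are thus natural in $X$, and $L_{\mathbf i}$ is a functor $\mathcal C_u\to\mathcal E$. We have
$$L_{\mathbf i}(X)L_{\mathbf j}(X')\cong L_{\mathbf{ij}}(X\otimes X'),\qquad L_{ss}(X)\cong L_\varnothing(X)\oplus L_s(\sigma_s\otimes X).\tag{6.1}$$

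**Lemma 6.1.** *If $\mathbf i,\mathbf i'$ are the two sides of a braid relation, then $L_{\mathbf i}(X)\cong L_{\mathbf i'}(X)$ in $\mathcal E$.*

*Proof.* We seek isomorphisms $\beta_w:\mathbf i\cdot w\to\mathbf i'\cdot w$, with $\beta_e=1$, that commute with the squares. It suffices to check this at right ascents $w<ws'$. Indeed, $\mathcal C_w$ then generates $\mathcal C_w\oplus\mathcal C_{ws'}$ as a right $\mathcal H_{s'}$-module.

*Rank two.* First work in the group generated by the two letters, with longest element $w_0$. The condition at an ascent determines $\beta_{ws'}$ from $\beta_w$. The only constraint is that both reduced words $\mathbf j$ for $w_0$ give the same $\beta_{w_0}$. Let
$$\Psi_{\mathbf i,\mathbf j}:\mathbf i\cdot w_0\to w_0\cdot\mathbf j$$
be the composite of squares that carries $\mathbf i$ past $\mathbf j$, starting at the state $e$. We must show that $\Psi_{\mathbf i',\mathbf j}^{-1}\Psi_{\mathbf i,\mathbf j}$ is independent of $\mathbf j$.

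If the two letters commute, then $\Psi_{\mathbf i,\mathbf j}$ is the identity when $\mathbf i$ and $\mathbf j$ apply the same letter first. Otherwise it is $B$ on the term with two genons. The condition is $B^2=1$, which holds.

Now let the letters be $a=(12)$ and $b=(23)$, and put $r=(13)$. At the states $e,a,b$, all four lists are $\mathbf 1,\sigma_a,\sigma_b$, and every $\Psi$ is the identity. The other states are as follows.

| | $ab$ | $ba$ | $w_0$ |
|---|---|---|---|
| $aba\cdot w_0$ | $\sigma_a\sigma_b$ | $\sigma_r\sigma_b$ | $\sigma_r\oplus\sigma_a\sigma_r\sigma_b$ |
| $bab\cdot w_0$ | $\sigma_r\sigma_a$ | $\sigma_b\sigma_a$ | $\sigma_r\oplus\sigma_b\sigma_r\sigma_a$ |
| $w_0\cdot aba$ | $\sigma_a\sigma_b$ | $\sigma_r\sigma_b$ | $\sigma_r\oplus\sigma_b\sigma_a\sigma_b$ |
| $w_0\cdot bab$ | $\sigma_r\sigma_a$ | $\sigma_b\sigma_a$ | $\sigma_r\oplus\sigma_a\sigma_b\sigma_a$ |
| $\Psi_{aba,aba}$, $\Psi_{bab,bab}$ | $1$ | $1$ | $B_1$ |
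| $\Psi_{bab,aba}$ | $\kappa B^2$ | $B$ | $B_2F_{\alpha_b}B_2$ |
| $\Psi_{aba,bab}$ | $B$ | $\kappa B^2$ | $B_2F_{\alpha_a}B_2$ |

In the last column, the $B_i$ act as the identity on the summand $\sigma_r$, and $F$ acts on the first factor of $(\mathbf 1\oplus\sigma\sigma)\otimes\sigma_r$.

To check the last three rows, let $(k,l)$ denote the square for the $k$th letter applied on the left and the $l$th letter applied on the right. A square is nontrivial only at a state where both letters are descents. For $\Psi_{aba,aba}$ this happens only for $(3,3)$ at $w_0$. For $\Psi_{bab,aba}$ it happens, in order, for $(2,3)$ at $w_0$, for $(3,3)$ at $ba$ and $w_0$, and for $(3,2)$ at $w_0$. Only $(3,3)$ at $w_0$ in this second list involves $(\kappa,F)$. The other two maps follow by exchanging $a$ and $b$.

At the states $ab$ and $ba$, the required identity is $\kappa B^3=1$. This is Proposition 4.1. At $w_0$ it rearranges to
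$$F_{\alpha_b}\,(B_2B_1^{-1}B_2)\,F_{\alpha_a}\,(B_2B_1^{-1}B_2)=1 .$$
By Lemma 3.2, each bracket is $KU$, where $U$ now denotes the double braiding of $\mathbf 1\oplus\sigma\sigma$ with $\sigma_r$. Since $r\alpha_a=-\alpha_b$, naturality gives $UF_{\alpha_a}=F_{-\alpha_b}U$. Using (4.1), the left side becomes
$$F_{\alpha_b}KF_{-\alpha_b}\,KU^2=1\oplus\kappa^3B_1U^2=1\oplus(\kappa\omega)^3=1 .$$

*General rank.* Write $w=yx$, with $y$ in the rank-two group and $x$ minimal in its coset. The list $\mathbf i\cdot w$ is $\mathbf i\cdot y$ with its states multiplied by $x$. Put $\beta_w=\beta_y$.

Let $s'$ be a right ascent of $w$. By Deodhar's lemma, either $xs'$ is again minimal, or $xs'=sx$ with $s$ one of the two letters. In the first case all squares involved are identities. In the second they are the squares of the rank-two group for $s$. ∎

**Proposition 6.2.** *The category $\mathcal C$ has a fusion category structure $\mathcal H=\mathcal H_n$, with product $\odot$, which contains every $\mathcal H_s$ and induces the bimodules of Lemma 5.1. For $X\in\mathcal C_u$, $X'\in\mathcal C_w$ and a reduced word $\mathbf i$ for $u$,*
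$$X\odot X'=\bigoplus_{M\in\mathbf i\cdot w}M\otimes X\otimes X' .\tag{6.2}$$

*Proof.* For reduced $\mathbf i$, the functor $L_{\mathbf i}$ is a section of the faithful evaluation functor, so it is fully faithful. By Lemma 6.1 and Matsumoto's theorem, its essential image depends only on $u$. Images for different $u$ have no nonzero morphisms between them.

By (6.1) and Lemma 6.1, the sum of these images is closed under composition. Its objects are summands of products of rigid objects, so they are rigid. Evaluation identifies this sum with $\mathcal C$. ∎

## 7. Properties of $\mathcal H_n$

### Dimensions

Let $\mathsf H_n$ be the Hecke algebra with basis $T_w$ and relations $T_s^2=1+zT_s$. By (6.2), the map
$$\varphi:K(\mathcal H_n)\to\mathsf H_n,\qquad \varphi(X)=d_0(X)\,T_w\quad(X\in\mathcal C_w),$$
is a ring homomorphism. Composing with $T_s\mapsto v$ gives the Frobenius–Perron dimension $\dim X=d_0(X)v^{\ell(w)}$. Hence
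$$\dim\mathcal H_n=N^n[n]!,\qquad [n]!:=\sum_w\varepsilon^{\ell(w)}=\psi_n/(\varepsilon-1)^n .$$
The only term of state $e$ in $\mathbf i\cdot u^{-1}$ is the empty word, so duals in $\mathcal H$ and $\mathcal C$ agree.

The category $\mathcal H$ is pseudo-unitary. Indeed, on its pivotalization the categorical dimension is a ring homomorphism bounded in absolute value by the Frobenius–Perron dimension [ENO1]. Equality holds for $\mathcal T$ and the copies of $\mathcal N$, and hence for all simple summands of their products.

### The modular categories

For $\xi\in\mathcal T$, the maps $c_{\xi,X}:\xi\odot X\to X\odot\xi$ form a half-braiding. It is enough to check multiplicativity when the second factor lies in some $\mathcal H_s$, and there it follows from the definition of normal form.

So $Z(\mathcal H_n)$ contains a nondegenerate copy of $\mathcal T$. We define $\mathcal D_n$ to be its centralizer. Thus $\mathcal D_n$ consists of the central objects $V$ whose half-braiding with each $\xi\in\mathcal T$ is $c_{\xi,V}$. The center is the Deligne product of these two factors, and
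$$\dim\mathcal D_n=N^n([n]!)^2=Q^n\psi_n^2 .\tag{7.1}$$

### Young subgroups

For a Young subgroup $W_J=\prod S_{n_i}$, put $\mathcal H_J=\bigoplus_{w\in W_J}\mathcal C_w$, and define $\mathcal D_J\subset Z(\mathcal H_J)$ as above. By (N1), all the rules act on the blocks separately. Thus $\mathcal H_J=\boxtimes_i\mathcal H_{n_i}$ and $\mathcal D_J=\boxtimes_i\mathcal D_{n_i}$.

Suppose $x\in W$ sends the simple roots of $W_J$ onto those of $W_{J'}$. Then $Z\mapsto{}^xZ$ is the equivalence $\mathcal H_J\to\mathcal H_{J'}$ that permutes the Deligne factors.

**Lemma 7.1.** *In this situation $\mathcal M_x=\bigoplus_{w\in xW_J}\mathcal C_w$ is an invertible $(\mathcal H_{J'},\mathcal H_J)$-bimodule. For $V\in\mathcal D_J$, its bimodule endofunctors $-\odot V$ and ${}^xV\odot-$ are isomorphic.*

*Proof.* The element $x$ is minimal in $W_{J'}x=xW_J$. So $\mathcal M_x=\mathcal H_{J'}\boxtimes_{\mathcal T}\mathcal C_x$ as a left module. For $P\in\mathcal C_x$ and $Z\in\mathcal H_J$ we have $c_{P,Z}:P\odot Z\to{}^xZ\odot P$. Its left-linear extension identifies the right action of $Z$ with right multiplication by ${}^xZ$ on the factor $\mathcal H_{J'}$.

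This identification is multiplicative in $Z$. It suffices to check this when the second factor lies in some $\mathcal H_s$. There it holds because the letters of $x$ create no genons, and the squares at a state $yx$ for $s$ are those at $y$ for $xsx^{-1}$. Invertibility follows.

Finally, the half-braiding of ${}^xV$ converts right multiplication into left multiplication. It is balanced over $\mathcal T$ because $V\in\mathcal D_J$. ∎

### An involution

**Lemma 7.2.** *The functor $\iota(X)={}^{w_0}\overline X$ extends to an action of $\mathbb Z/2$ on $\mathcal H_n$. It preserves both factors of the center, and it acts on $\Gamma$ by $-w_0$.*

*Proof.* For $n=2$, the functor $\iota$ fixes each $(g,-g)$ and fixes $\sigma$ up to isomorphism. Choose $f:\iota\sigma\to\sigma$ preserving a nonzero morphism $\mathbf 1\to\sigma\sigma$. Then $f$ intertwines $\iota(F)$ with $F$, and $f\circ\iota(f)=\pm1$. It intertwines $j$ up to a sign. That sign is $+1$, because $\iota$ preserves the braiding, whereas changing $j$ to $-j$ negates $B$ on $\sigma\sigma$.

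For general $n$, it follows that $\iota$ carries the genon and datum for $\alpha$ to those for $-w_0\alpha$. This map permutes the simple roots. So $\iota$ preserves all the rules of Section 5 and induces an autoequivalence of $\mathcal H_n$.

Its square is the identity functor, with tensor structure $(\pm1)^k$ on terms with $k$ genons. The scalars $(\pm1)^{\ell(w)}$ on $\mathcal C_w$ give an $\iota$-invariant monoidal isomorphism from this square to the identity. The last assertions hold because $\iota$ preserves $c$. ∎

# Part III. Reduction to cuspidal objects

## 8. The Hopf algebra

For a fusion subcategory $\mathcal H'\subset\mathcal H$, let $\operatorname{Res}:Z(\mathcal H)\to Z(\mathcal H')$ take the part of an object lying in $\mathcal H'$, with the restricted half-braiding. Let $\operatorname{Ind}$ be its adjoint. The object $\operatorname{Ind}V$ is the coend of $H\odot V\odot H^*$ over $H\in\mathcal H$, balanced over $\mathcal H'$. Consequently, for $V\in Z(\mathcal H')$ and $V'\in Z(\mathcal H'')$,
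$$\operatorname{Hom}(\operatorname{Ind}V,\operatorname{Ind}V')=\operatorname{Nat}(-\odot V,\ V'\odot-).\tag{8.1}$$
The right side consists of transformations of $(\mathcal H'',\mathcal H')$-bimodule endofunctors of $\mathcal H$.

For Young subgroups, $\operatorname{Res}$ preserves twists and commutes with tensoring by the central copy of $\mathcal T$. It sends $\mathcal D_n$ to $\mathcal D_J$, so $\operatorname{Ind}$ sends $\mathcal D_J$ to $\mathcal D_n$.

**Lemma 8.1 (Mackey formula).** *For $V\in\mathcal D_J$ and $V'\in\mathcal D_{J'}$,*
$$\operatorname{Hom}(\operatorname{Ind}V,\operatorname{Ind}V')=\bigoplus_x\operatorname{Hom}({}^x\!\operatorname{Res}V,\ \operatorname{Res}V').$$
*Here $x$ runs over the minimal representatives of $W_{J'}\backslash W/W_J$. The restrictions are to $W_I=W_J\cap x^{-1}W_{J'}x$ and $W_{I'}=xW_Ix^{-1}$.*

*Proof.* Apply (8.1) to each double coset. Its elements factor uniquely as $uyu'$, with lengths adding, where $y\in xW_I$ and $u,u'$ are minimal representatives of $W_{J'}/W_{I'}$ and $W_I\backslash W_J$. Products with additive lengths are undeformed. So the bimodule of this double coset is
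$$\mathcal H_{J'}\boxtimes_{\mathcal H_{I'}}\mathcal M_x\boxtimes_{\mathcal H_I}\mathcal H_J ,$$
where $\mathcal M_x$ is the bimodule of Lemma 7.1 for $I,I'$.

Transformations on an induced bimodule are the same as $(\mathcal H_{I'},\mathcal H_I)$-linear transformations on $\mathcal M_x$. There the two functors take values in degrees $xW_J$ and $W_{J'}x$, whose intersection is $xW_I$. So only $\operatorname{Res}V$ and $\operatorname{Res}V'$ contribute. Now apply Lemma 7.1. ∎

Put $\mathcal F=\mathbb Z\oplus\bigoplus_{n\ge1}K(\mathcal D_n)$, with product $\operatorname{Ind}$ and coproduct $\operatorname{Res}$. These operations are adjoint and have nonnegative coefficients in the basis of simple objects. Lemma 8.1 for two-block subgroups is the Hopf axiom.

Call a simple object *cuspidal* if all its proper restrictions vanish. Zelevinsky's structure theorem for positive self-adjoint Hopf algebras [Z, Ch. I] gives
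$$\mathcal F=\bigotimes_{X\text{ cuspidal}}\Lambda_X .\tag{8.2}$$
Each $\Lambda_X$ is a copy of the Hopf algebra $\Lambda$ of symmetric functions, with $p_1=X$. The simple objects are the products of Schur functions. Each identification with $\Lambda$ is unique up to transposing partitions.

This proves part 2 of Theorem 2.1. It also proves the twist formula, since $\operatorname{Res}$ preserves twists.

## 9. Traces on the Hecke algebra

Let $w_c$ be a Coxeter element. For $V\in\mathcal D_n$ put
$$m(V)=\sum_{Y\in\operatorname{Irr}\mathcal C_{w_c}}[V:Y],\qquad \Delta(V)=\frac{\dim V}{\psi_n}.$$

**Proposition 9.1.** *Both $m$ and $\Delta$ are ring homomorphisms on $\mathcal F$. For a primitive element $p$ of degree $n$,*
$$\Delta(p)=\frac{m(p)}{\varepsilon^n-1}.\tag{9.1}$$

*Proof.* Let $f_V(T_w)$ be the coefficient of $T_w$ in $\varphi(V)$. Since $\varphi(V)$ is central, $f_V$ is a trace on $\mathsf H_n$. Restricting $V$ restricts this trace.

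Inducing $V$ induces the trace. To see this, let $V\in\mathcal D_J$, let $Y\in\mathcal C_w$ be simple, and let $\mathbf i$ be a reduced word for $w$. Apply (8.1) with $\mathcal H''=\mathrm{Vec}$. As a right module, $\mathcal H$ is the sum of the $\mathcal C_x\boxtimes_{\mathcal T}\mathcal H_J$ over minimal representatives $x$ of $W/W_J$. On $\mathcal C_x$, the functor $-\odot V$ is ${}^xV\otimes-$. Hence
$$[\operatorname{Ind}V:Y]=\sum_x\ \sum_{M\in\mathbf i\cdot x}\dim\operatorname{Hom}_{\mathcal C}({}^xV,\,M\otimes Y).$$
Multiply by $d_0(Y)$ and sum over $Y$. Whenever the degrees match, $\sum_Yd_0(Y)\dim\operatorname{Hom}(P,M\otimes Y)=d_0(P)d_0(M)$. We obtain
$$f_{\operatorname{Ind}V}(T_w)=\sum_x\sum_{u\in W_J}[T_wT_x:T_xT_u]\,f_V(T_u),$$
which is the formula for an induced character.

Expand $f_V$ in the irreducible characters $\chi^\lambda$ of $\mathsf H_n$, and replace $\chi^\lambda$ by $s_\lambda$. We have shown that this defines a homomorphism of Hopf algebras $\operatorname{ch}:\mathcal F\to\Lambda\otimes\mathbb R$.

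Now $\sum_wv^{\ell(w)}T_w$ is $[n]!$ times the idempotent of the character $\chi^{(n)}$. Also, $z\chi^\lambda(T_{w_c})$ is the value of $s_\lambda$ at $p_k=v^k-v^{-k}$ [Ra]. By Lemma 3.1, $f_V(T_{w_c})=z^{n-1}m(V)$. Therefore
$$\frac{\dim V}{[n]!}=\operatorname{ch}(V)\big|_{p_k=1},\qquad z^n\,m(V)=\operatorname{ch}(V)\big|_{p_k=v^k-v^{-k}} .$$
Both functions are multiplicative. If $p$ is primitive, then $\operatorname{ch}(p)$ is a multiple of $p_n$. Comparing the two evaluations gives (9.1). ∎

In particular, $m(X)$ is a positive integer for every cuspidal $X$.

**Lemma 9.2.** *If $X$ is cuspidal and $m(X)=1$, then $\Lambda_X$ can be identified with $\Lambda$ so that*
$$\Delta(s_\lambda)=s_\lambda(\varepsilon_X^{-1},\varepsilon_X^{-2},\dots).$$

*Proof.* The homomorphism $m$ takes nonnegative integer values on Schur functions, and $m(h_2)+m(e_2)=1$. Transposing if necessary, assume $m(e_2)=0$. For $k\ge2$, $e_k$ occurs in $e_2p_1^{k-2}$, so $m(e_k)=0$. Hence $m(p_k)=1$ for all $k$. By (9.1), $\Delta(p_k)=1/(\varepsilon_X^k-1)=\sum_{i\ge1}\varepsilon_X^{-ik}$. ∎

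# Part IV. Counting the cuspidal objects

## 10. A lower bound for the sum of dimensions

Put $P_n=(Q;Q^2)_{\lceil n/2\rceil}$.

**Proposition 10.1.** *We have*
$$\sum_{V\in\operatorname{Irr}\mathcal D_n}\Delta(V)\ \ge\ \frac{P_n^2}{(Q;Q)_n}.$$

*Proof.* Form the crossed product $\widetilde{\mathcal H}=\mathcal H\oplus\mathcal H\iota$ using Lemma 7.2. It is pseudo-unitary. Let $\nu$ denote the second Frobenius–Schur indicator. Let $b_0$ and $b_1$ be the sums of $\nu(Y)\dim Y$ over the simple objects of $\mathcal H$ and of $\mathcal H\iota$, respectively.

*1. Passing to the center.* For a spherical fusion category $\mathcal K$, with simple central objects $V_i$ of dimensions $d_i$ and twists $\theta_i$, Ng and Schauenburg [NS, Theorems 4.1 and 7.5] give
$$\nu(Y)=\frac1{\dim\mathcal K}\sum_i[V_i:Y]\,d_i\theta_i^2,\qquad \nu(V_k)=\frac1{(\dim\mathcal K)^2}\sum_{i,l}N_{il}^k\,d_id_l\,\frac{\theta_i^2}{\theta_l^2}.$$
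Applied to $\mathcal H$, these show that the sum of $\nu(V)\dim V$ over $\operatorname{Irr}Z(\mathcal H)$ is $b_0^2$. Applied to $\widetilde{\mathcal H}$, they show that the same sum over the even part of $Z(\widetilde{\mathcal H})$ is $b_0^2+b_1^2$.

That even part is the equivariantization $Z(\mathcal H)^{\mathbb Z/2}$ [GNN]. Compare the two sums on each $\iota$-orbit.

- A free orbit $\{V,\iota V\}$ gives one equivariant simple object. The contributions agree unless $V^*\cong\iota V$, and then they differ by $\pm2\dim V$.
- A fixed $V$ gives two equivariant simple objects. If $V$ is not self-dual, both contributions vanish. Otherwise the two objects are dual to each other, or both have indicator $\nu(V)$. The difference is then $\pm\dim V$.

So $b_1^2$ is a sum of terms $\pm\dim V$ over the simple $V$ with $\iota V\cong V^*$. Write $V=V_0\boxtimes\xi$ with $V_0\in\mathcal D_n$ and $\xi\in\Gamma$. The condition forces $w_0\xi=\xi$, which leaves $N^{\lceil n/2\rceil}$ choices. Thus
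$$b_1^2\le N^{\lceil n/2\rceil}\sum_{V\in\operatorname{Irr}\mathcal D_n}\dim V.\tag{10.1}$$

*2. The self-dual objects of $\mathcal H\iota$.* For simple $Y\in\mathcal C_w$, the object $Y\iota$ is self-dual exactly when $\iota(Y)^*\cong Y$. This requires $y=w_0w$ to be an involution.

In that case $Y\mapsto\iota(Y)^*$ is an affine involution, with linear part $w_0$, of a torsor under $\Gamma/(1-w)\Gamma$. This group has odd order. So there are $N^{k(w)}$ fixed points, where $k(w)$ is the number of orbits of $\langle w_0,y\rangle$ on $\{1,\dots,n\}$. The corresponding objects $Y\iota$ are conjugate under $\Gamma$, and hence have a common indicator.

This indicator is $\nu(\iota)$, by induction on $\ell(w)$. For $w=e$, take $Y=\mathbf 1$. For $w\neq e$, choose a left descent $s$ and put $s^*=w_0sw_0$. Let $w'=sw$ if $sw=ws^*$, and $w'=sws^*$ otherwise. Then $w_0w'$ is an involution, and $w'$ is shorter than $w$ by one or two, respectively.

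Take a self-dual $Y'\iota$ with $Y'\in\mathcal C_{w'}$. The object $\sigma_s\odot Y'\iota\odot\sigma_s^*$ has a nondegenerate form of symmetry $\nu(\iota)$. By (5.1), its component in $\mathcal C_w\iota$ is a single $\otimes$-product of $Y'$ with two or three genons. By Lemma 3.1, the number of its simple summands is a power of $z$, and so is odd. Some self-dual summand therefore has odd multiplicity. An odd-dimensional space has no nondegenerate alternating form, so that summand has indicator $\nu(\iota)$.

*3. Evaluating $b_1$.* Let $\delta\in\{0,1\}$ be the parity of $n$. An orbit of $\langle w_0,y\rangle$ containing a fixed point of $w_0$ or $y$ is one cycle of $w$. There are $(\operatorname{fix}y+\delta)/2$ such orbits. Every other orbit consists of two cycles. Therefore
$$|b_1|=\sum_wN^{k(w)}z^{\,n-\operatorname{cyc}(w)}v^{\ell(w)}=z^{\,n+\delta/2}\,v^{n(n-1)/2}S_n,\qquad S_n=\sum_{y^2=e}z^{\operatorname{fix}(y)/2}\,v^{-\ell(y)} .$$
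Deleting a transposition $(i,n+1)$ from an involution removes $2(n-i)+1$ inversions. Hence
$$S_{n+1}=z^{1/2}S_n+z^{-1}(1-Q^n)S_{n-1}.$$
Checking even and odd $n$ separately gives $P_{n+1}=(1-Q)P_n+Q(1-Q^n)P_{n-1}$. It follows that $S_n=v^nz^{-n/2}P_n$, and
$$b_1^2=N^{\lceil n/2\rceil}\,\varepsilon^{n(n+1)/2}P_n^2 .$$
Substitute this in (10.1) and divide by $\psi_n=\varepsilon^{n(n+1)/2}(Q;Q)_n$. ∎

## 11. Proof of the theorem

It remains to prove that $|\Theta_n|=o_n$ and that $m(X)=1$ for every cuspidal $X$. We compare $\mathcal F$ with a model that has $o_d$ cuspidal labels of degree $d$, and values $\Delta_\lambda$ given by Lemma 9.2.

The definition of $o_d$ says that
$$\zeta(t):=\prod_d(1-t^d)^{-o_d}=\frac{(1-t)^2}{(1-\varepsilon t)(1-Qt)}.$$
Telescoping gives $\prod_{i\ge1}\zeta(tQ^i)=(1-Qt)/(1-t)$. Write $|\lambda|$ for the total degree of a label. The Cauchy identity gives
$$\sum_\lambda\Delta_\lambda^2\,t^{|\lambda|}=\prod_{i,k\ge1}\zeta(tQ^{i+k})=\frac1{1-Qt}.\tag{11.1}$$
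Schur's identity $\sum_\lambda s_\lambda=\prod_i(1-x_i)^{-1}\prod_{i<k}(1-x_ix_k)^{-1}$ gives
$$\sum_\lambda\Delta_\lambda\,t^{|\lambda|}=\prod_i\zeta(tQ^i)\prod_{i<k}\zeta(t^2Q^{i+k})=(1-Qt)(1+t)\,\frac{(t^2Q^3;Q^2)_\infty}{(t^2;Q^2)_\infty}.$$
By the $q$-binomial theorem, the last quotient is $\sum_kt^{2k}(Q^3;Q^2)_k/(Q^2;Q^2)_k$. Multiplying out, we find
$$\sum_{|\lambda|=n}\Delta_\lambda=\frac{(Q;Q^2)_{\lceil n/2\rceil}}{(Q^2;Q^2)_{\lfloor n/2\rfloor}}=\frac{P_n^2}{(Q;Q)_n}.\tag{11.2}$$

*Proof of Theorem 2.1.* Assume the two remaining assertions in degrees below $n$. By (8.2) and Lemma 9.2, the noncuspidal simple objects of $\mathcal D_n$ then match those of the model, with the same values of $\Delta$.

By (9.1), a cuspidal $X$ of degree $n$ has $\Delta(X)=m(X)/(\varepsilon^n-1)$. Compare (7.1) with (11.1), and Proposition 10.1 with (11.2). After cancelling the noncuspidal terms, we obtain
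$$\sum_{X\in\Theta_n}m(X)^2=o_n,\qquad\sum_{X\in\Theta_n}m(X)\ge o_n .$$
The $m(X)$ are positive integers. So they all equal one, and $|\Theta_n|=o_n$. This completes the induction.

Lemma 9.2 and the multiplicativity of $\Delta$ now give the dimension formula. The generating function of the ranks is $\prod_{k\ge1}\zeta(t^k)$. ∎

**Remark 11.1.** The theorem counts the cuspidal objects. It does not produce a matrix $\gamma$ from $\mathcal N$, or a canonical bijection with its orbits. The cuspidal twists and the $S$-matrix of $\mathcal D_n$ are not determined here, and unitarity is not claimed. Even $|G|$ is not treated; oddness is used in Proposition 4.1 and in step 2 of Proposition 10.1.
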